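\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm,mdframed}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cX}{\mathcal{X}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{The Exact Soundness of Direct Product Testing\\ on High Dimensional Expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The direct product tester on a simplicial complex compares the assignments of two $k$-faces on $s$ common vertices. Bafna and Minzer tied its soundness on spectral high dimensional expanders to \emph{weak Unique-Games (UG) coboundary expansion}, through a necessary condition and a sufficient condition whose parameters do not match. We give a characterization in which they match. The soundness threshold is exactly $1/m$, where $m$ is the least list size at which weak UG coboundary expansion fails.

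The sufficient direction holds for acceptance probability $\delta\geq C(s/k+1/s)$, which is the optimal range up to the constant. It gives agreement arbitrarily close to $\delta$, allows any alphabet, and on two-sided expanders uses no faces larger than $k$. Earlier criteria needed $k$ exponential in $1/\delta$. The proof goes through an inverse theorem with no topological hypothesis: on any sufficiently good spectral expander, an accepted table correlates with a multi-valued function having at most about $1/\delta$ branches.

Finally, we construct bounded degree complexes showing that every threshold $1/m$ occurs, that ordinary coboundary expansion is not sufficient, and that UG coboundary expansion is not necessary. The last example answers a question left open by Bafna and Minzer and by Dikstein and Dinur.
\end{abstract}

\section{Introduction}
A function $f\colon[n]\to\Sigma$ can be encoded by listing its restrictions to a family of $k$-element sets. Direct product testing, which goes back to Goldreich and Safra~\cite{GS}, asks whether a table that claims to be such an encoding can be checked by comparing two of its entries. For applications to PCPs the family should be sparse, and the test should say something even when it accepts with a small probability $\delta$. Dinur and Kaufman~\cite{DK} proposed the faces of a high dimensional expander (HDX) as such a family. This paper determines how small $\delta$ can be on a spectral HDX.

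\subsection{Direct Product Testing on Simplicial Complexes}
We use the conventions of~\cite{BM}, except that we allow weights. In a $d$-dimensional complex $X$, the set $X(j)$ consists of the faces with $j$ vertices. A distribution $\mu_d$ of full support on $X(d)$ induces $\mu_j$ on $X(j)$ by passing to a uniform subset. The link $X_I$ is obtained by conditioning on containing $I$ and then deleting $I$. The complex is a \emph{$\gamma$ one-sided (two-sided) local spectral expander} if, for every face $I$ with $|I|\leq d-2$, the random walk on the graph of $X_I$ has second eigenvalue (singular value) at most $\gamma$.

A \emph{table} $F$ assigns a string $F[A]\in\Sigma^A$ to each $A\in X(k)$, where $\Sigma$ is finite. We write $\Delta$ for fractional Hamming distance.
\begin{mdframed}
\textbf{The $(k,s)$ direct product test.}
\begin{enumerate}
\item Sample $I\sim\mu_s$.
\item Sample $A,A'\sim\mu_k$ independently, conditioned on containing $I$.
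\item Accept if $F[A]|_I=F[A']|_I$.
\end{enumerate}
\end{mdframed}
In~\cite{BM} the two queries are drawn inside a common $d$-face, with $d\gg k$. By Lemma~\ref{lem:indep} this changes the acceptance probability by $O(k^2/d+k^2\gamma)$, so our results apply to that version as well.

\subsection{Unique-Games Coboundary Expansion}
The graph $G_t[X]$ has vertex set $X(t)$. A random edge $(u,v)$ is a random split of a face drawn from $\mu_{2t}$, and a random triangle $(u,v,w)$ is a random split of a face drawn from $\mu_{3t}$. An \emph{instance} over $S_m$ assigns permutations $\pi(u,v)=\pi(v,u)^{-1}\in S_m$ to the edges. The \emph{value} of $g\colon X(t)\to S_m$ is $\Pr[\pi(u,v)=g(u)g(v)^{-1}]$.

\begin{definition}[\cite{BM}]
An instance is \emph{$(1-\xi)$-triangle consistent} if $\pi(u,v)\pi(v,w)=\pi(u,w)$ with probability at least $1-\xi$. It is \emph{$(1-\xi)$-strongly triangle consistent} if there are distinct strings $L_1(u),\dots,L_m(u)\in\{0,1\}^u$ for each $u\in X(t)$, and sets $L'(T)\subseteq\{0,1\}^T$ for $T\in X(3t)$, such that with probability at least $1-\xi$,
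\begin{equation}\label{eq:strong}
L'(u\cup v\cup w)=\big\{L_i(u)\circ L_{\pi(v,u)i}(v)\circ L_{\pi(w,u)i}(w)\ :\ i\in[m]\big\}.
\end{equation}
\end{definition}
Here $\circ$ is concatenation. Comparing \eqref{eq:strong} for $(u,v,w)$ and $(v,u,w)$ shows that the second property implies $(1-2\xi)$-triangle consistency. As in \cite[Claim A.1]{BM}, this uses that the strings are distinct.

\begin{definition}[\cite{BM}]
$X$ is an \emph{$(m,r,\xi)$ UG coboundary expander} if for all $t\leq r$, every $(1-\xi)$-triangle consistent instance over $S_m$ on $G_t[X]$ has an assignment of value at least $2/3$. It is a \emph{weak} $(m,r,\xi)$ UG coboundary expander if this holds for every $(1-\xi)$-strongly triangle consistent instance.
\end{definition}
The definition in~\cite{BM} has a parameter $1-c$ in place of $2/3$. Lemma~\ref{lem:correct} shows that value $2/3$ can always be improved to $1-O(\xi+r^2\gamma)$.

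\paragraph{Earlier work.}
On the complete complex the test is sound for $\delta\geq k^{-\Omega(1)}$~\cite{DG,IKW}. On spectral expanders it is sound for $\delta$ close to $1$~\cite{DK,DD19,KP}. For small $\delta$, the main theorem of Bafna and Minzer~\cite{BM} says that weak UG coboundary expansion is necessary and sufficient, but its two directions use different parameters. Sufficiency assumes expansion for list sizes up to $O(\delta^{-12})$ with $\xi=e^{-o(r)}$, and yields agreement $\Omega(\delta^{12})$. It needs $\delta\geq1/\log k$ and $d$ at least exponential in $1/\delta$. Necessity concerns list sizes up to $1/\delta$, and needs $\xi\leq k^{-\Omega(r)}$.

Independently, Dikstein and Dinur~\cite{DDa} showed that for $\delta\geq\Omega(1/\log k)$ an accepted table comes from a cover of $X$ of degree $\mathrm{poly}(1/\delta)$, provided that $X$ is a swap cosystolic expander. Both papers pass through list agreement, which was linked to coboundary expansion in~\cite{GK}. Both leave open whether UG coboundary expansion, which in~\cite{DDa} takes the form of swap coboundary expansion, is itself necessary. Later works verify these criteria for explicit complexes~\cite{DDb,BLM,DDL,OS} and apply them to PCPs and large alphabets~\cite{BMV}. Most recently, Dikstein, Oppenheim and Valentiner-Branth~\cite{DOV} obtained $\xi=r^{-O(1)}$ for bounded degree complexes. In these works $k$ remains at least exponential in a power of $1/\delta$.

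\subsection{Main Results}
\subsubsection{The Soundness Threshold}
An \emph{HDX sequence} $\cX=(X_i)$ consists of $d_i$-dimensional $\gamma_i$ one-sided local spectral expanders with $d_i\to\infty$ and $\gamma_i\to0$. Say that $\delta$ is \emph{sound} for $\cX$ if for every $\eps>0$ there is $\eta>0$ such that the following holds for all large $k$, and then all large $i$. For every Boolean table on $X_i(k)$ that passes the $(k,\lfloor\sqrt k\rfloor)$ test with probability at least $\delta$, some $f\colon X_i(1)\to\{0,1\}$ satisfies $\Pr_A[\Delta(F[A],f|_A)\leq\eps]\geq\eta$. The \emph{threshold} $\delta^*(\cX)$ is the infimum of the sound values.

\begin{theorem}\label{thm:threshold}
For every HDX sequence $\cX$ and every $m\geq1$, the following are equivalent.
\begin{enumerate}
\item $\delta^*(\cX)<1/m$.
\item $\delta^*(\cX)\leq1/(m+1)$.
\item There is $\xi>0$ such that for every $r$, all but finitely many $X_i$ are weak $(m',r,\xi)$ UG coboundary expanders for all $m'\leq m$.
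\item For every $\lambda>0$ there are arbitrarily large $r$ such that all but finitely many $X_i$ are weak $(m',r,e^{-\lambda r})$ UG coboundary expanders for all $m'\leq m$.
\end{enumerate}
Thus $\delta^*(\cX)=1/m$ for the least $m$ at which these conditions fail, and $\delta^*(\cX)=0$ if they never fail. In the latter case the test has soundness $O_\eps(1/\sqrt k)$: for every $\eps$, all large $k$ and then all large $i$, acceptance $\delta\geq C/(\eps\sqrt k)$ implies $\Pr_A[\Delta(F[A],f|_A)\leq\eps]\geq\delta/2$ for some $f$, where $C$ is absolute.
\end{theorem}
The third condition is trivial for $m=1$, so spectral expansion alone gives $\delta^*\leq1/2$.

\subsubsection{The Quantitative Characterization}
In the following theorems $C$ is a sufficiently large absolute constant and $\alpha,\eps,\eta,\xi\in(0,1/2]$.

\begin{theorem}[Weak UG coboundary is necessary]\label{thm:nec}
Let $m,r\geq1$, $k\geq Cmr/\eta$ and $1\leq s\leq k$. Let $X$ be a $\gamma$ two-sided local spectral expander of dimension at least $2k$, with $\gamma\leq(\alpha/k)^C$. Suppose that for every Boolean table passing the $(k,s)$ test with probability at least $(1-\alpha)/m$ there is $f$ with $\Pr_A[\Delta(F[A],f|_A)\leq\frac1{20r}]\geq\eta$. Then $X$ is a weak $\big(m,r,(\frac{\alpha}{Cm})^3\big)$ UG coboundary expander.
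\end{theorem}

The error $\xi$ obtained here does not depend on $r$ or $k$. For the converse we assume
\begin{equation}\label{eq:params}
\delta\geq C\max\Big(\frac{s}{\alpha k},\frac1{\alpha^3\eps s}\Big),\qquad
\frac{C}{\eps\delta}\log\frac2{\alpha\delta\xi}\leq r\leq\frac k{20},\qquad
\gamma\leq(\xi/k)^C .
\end{equation}

\begin{theorem}[Weak UG coboundary is sufficient]\label{thm:suf}
Assume \eqref{eq:params}. Let $X$ be a $\gamma$ two-sided local spectral expander of dimension at least $k$ which is a weak $(m,r,\xi)$ UG coboundary expander for all $m\leq\frac1{(1-\alpha)\delta}$. If a table $F$ over any finite alphabet $\Sigma$ passes the $(k,s)$ test with probability at least $\delta$, then there is $f\colon X(1)\to\Sigma$ with
\[
\Pr_{A\sim\mu_k}\big[\Delta(F[A],f|_A)\leq\eps\big]\geq(1-\alpha)\delta .
\]
\end{theorem}
For fixed $\alpha$, both lower bounds on $\delta$ in \eqref{eq:params} are needed up to a constant factor (Section~\ref{sec:opt}). Taking $\delta$ constant and $s$ a small constant times $k$ allows $\eps=O(1/k)$, so the theorem also covers the regime of \cite[Theorem 5.1]{BM}. One-sided expansion is enough when $d\geq\mathrm{poly}(k/\xi)$, because the $k$-skeleton of a $\gamma$ one-sided expander is a $\max(\gamma,\frac1{d-k+1})$ two-sided expander~\cite{DK}.

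\subsubsection{An Inverse Theorem for All Spectral Expanders}
Theorem~\ref{thm:suf} follows from a description of accepted tables that needs no topological assumption. We write $W\subseteq_jB$ for a uniformly random $j$-subset of $B$.

\begin{definition}
An \emph{$m$-valued function} on levels $r,\dots,\ell$ with error $\xi$ assigns a set $L(W)\subseteq\Sigma^W$ to each face with $r\leq|W|\leq\ell$, so that the following holds for each $j\in[r,\ell]$. With probability at least $1-\xi$ over $B\sim\mu_\ell$ and $W\subseteq_jB$, we have $|L(B)|=m$ and restriction is a bijection from $L(B)$ to $L(W)$.
\end{definition}

\begin{theorem}\label{thm:inv}
Assume \eqref{eq:params} and put $\ell=\lfloor k/5\rfloor$. Let $X$ be a $\gamma$ two-sided local spectral expander of dimension at least $k$, and let $F$ pass the $(k,s)$ test with probability at least $\delta$. Then for some $m\geq1$ there is an $m$-valued function $L$ on levels $r,\dots,\ell$ with error $\xi$ such that
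\[
\Pr_{A\sim\mu_k,\ B\subseteq_\ell A}\big[\Delta(F[A]|_B,\sigma)\leq\eps\text{ for some }\sigma\in L(B)\big]\geq(1-\alpha)m\delta .
\]
In particular $m\leq\frac1{(1-\alpha)\delta}$.
\end{theorem}

\subsubsection{Separating the Notions of Coboundary Expansion}
One might hope to replace the weak notion in Theorem~\ref{thm:threshold} by UG coboundary expansion, or by ordinary coboundary expansion, which is the case $r=1$. Neither is possible.

\begin{theorem}\label{thm:examples}
There are HDX sequences with each of the following properties.
\begin{enumerate}
\item The threshold is $0$, yet for each $t\geq2$ and all large $i$, some fully triangle consistent instance over $S_2$ on $G_t[X_i]$ has maximum value $1/2+o(1)$.
\item The threshold is $1/m$, for any prescribed $m\geq2$.
\item The threshold is $1/3$, yet for all $m,r$ and all large $i$, $X_i$ is an $(m,r,4^{-r}/C)$ UG coboundary expander.
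\end{enumerate}
In each case $X_i$ may be chosen arbitrarily from an infinite family of bounded degree.
\end{theorem}
The third item also shows that the necessary condition of~\cite{BM} is not sufficient, and that the rate $e^{-o(r)}$ in their sufficient condition cannot be relaxed to $e^{-O(r)}$.

\subsection{Proof Overview}
\textbf{Charts.} As in~\cite{DG,IKW}, fixing the answers on a small face and taking pluralities gives a function on its link. We call such a partial solution a \emph{chart}. We first show that two random charts are $\rho$-close with probability $\theta\geq(1-O(\alpha))\delta$, where $\rho/\theta\leq\eps$.

\medskip\noindent\textbf{Collapsing.} The main step makes close charts equal, up to an error that vanishes with $\gamma$. Call a chart heavy if its $\rho$-ball has measure at least $\theta$. Around any chart there is a shell of width $O(\rho)$ and radius $O(\rho/\theta)$ with measure at most $\theta/2$, as in region growing~\cite{LR}. No heavy chart lies in the middle of that shell, so the ball it bounds never separates a heavy chart from its neighbors. We replace each chart by a vote among the centers of the balls containing it. A heavy chart and its neighbors then have the same voters.

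\medskip\noindent\textbf{Getting lists.} If two of the resulting classes are still close, we collapse again with $\theta$ multiplied by $3/2$. The displacements form a geometric series, and only the error of the last round matters. The final classes are well separated, and their restrictions form the lists. This replaces the list decoding inside large faces in~\cite{BM,DDa}, where the exponential losses arise. From those papers we keep the use of a generic threshold to stabilize lists, and the passage from lists to a UG instance. The same collapsing step proves necessity, since it turns an instance with constant error into a table that passes the test.

\medskip\noindent\textbf{The examples.} We take the quotient of a UG coboundary expander by a finite group. If the group moves edges but fixes all vertices, it creates an obstruction that assignments to vertices cannot detect. If it is generated by elements that fix some vertices and move others, the test detects an obstruction that ordinary coboundary expansion misses. The second effect is a robust form of Armstrong's theorem on orbit spaces~\cite{Arm}.

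\section{Preliminaries}
Constants in $O(\cdot)$ are absolute. Distributions are viewed as vectors with the Euclidean norm, and $p|_W$ denotes the marginal on $W$ of a distribution $p$ on strings. We use Chernoff's bound in the following form. If a uniform subset of given size meets a set $Z$ in $\mu$ points in expectation, then it meets $Z$ in at most $\mu/2$ points with probability at most $e^{-\mu/8}$.

\subsection{Properties of Local Spectral Expanders}
Let $X$ be a $d$-dimensional $\gamma$ two-sided local spectral expander. Faces of given sizes are \emph{jointly random} if they are disjoint blocks of a uniformly ordered $D\sim\mu_d$. The next lemma is the swap walk bound of~\cite{DD19,AJT}.

\begin{lemma}\label{lem:indep}
Let $S,T,U$ be jointly random and let $\psi=\psi(S,T)$ be vector valued. Conditioned on any value of $S$,
\[
\big\|\E[\psi\mid S,U]-\E[\psi\mid S]\big\|_{L^2}\leq|T||U|\gamma\,\|\psi\|_{L^2}.
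\]
\end{lemma}
\begin{proof}
For $|T|=|U|=1$ this is the definition, applied to each coordinate. The assertion bounds the norm of an operator whose adjoint exchanges $T$ and $U$. So we may assume $U=U'\cup\{v\}$ with $U'\neq\emptyset$. Apply induction to $(T,v)$ in the link of $S\cup U'$ and to $(T,U')$ in the link of $S$, and add the errors.
\end{proof}

\begin{lemma}\label{lem:tools}
The following hold in $X$ and in each of its links.
\begin{enumerate}
\item If two labelings $a(S,T)$ and $a'(S,U)$ agree with probability $1-\zeta$, then $a$ agrees with a function of $S$ with probability at least $1-\zeta-|T||U|\gamma$.
\item Let $Z$ be a set of vertices of measure $\beta$. A random $j$-face avoids $Z$ with probability $(1-\beta)^j\pm j^2\gamma$, and the fraction of its vertices in $Z$ has variance at most $\beta(1/j+\gamma)$.
\item If $A\sim\mu_k$, $J\subseteq_jA$ and $\|\psi(A)\|\leq1$, then $\E\|\E[\psi\mid J]-\E\psi\|^2\leq2j/k+j^2\gamma$.
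\end{enumerate}
\end{lemma}
\begin{proof}
For (1), given $S$, the probability of agreement is within $|T||U|\gamma$ of the inner product of the laws of $a$ and $a'$. That inner product is at most the largest probability of a value of $a$. For (2), reveal the vertices one at a time, and note that the indicators of two vertices lying in $Z$ have covariance at most $\gamma\beta$.

For (3), take $N=\lfloor k/j\rfloor$ disjoint blocks $J_i$ of $A$ and put $\psi_i=\E[\psi\mid J_i]-\E\psi$. These have a common $L^2$ norm $a$, and their pairwise inner products are at most $j^2\gamma a^2$. Hence $Na^2=\langle\psi,\sum_i\psi_i\rangle\leq a\sqrt{N+N^2j^2\gamma}$.
\end{proof}

We also need exact agreement in the high soundness regime~\cite{DK,DD19}. Kaufman and Pham~\cite{KP} prove that on a $2t$-dimensional $\frac1{4t}$ one-sided expander, a table rejected by the $(2t,t)$ test with probability $\zeta$ equals a direct product on all but an $O(\zeta)$ fraction of the faces. We use this as follows.

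\begin{theorem}[\cite{KP}]\label{thm:99}
Let $Y$ be a $\frac1{4t}$ one-sided local spectral expander of dimension at least $2t$. Let $a,b$ be tables on $Y(t),Y(2t)$ over any finite alphabet, with $\Pr_{T,\,w\subseteq_tT}[b(T)|_w\neq a(w)]=\zeta$. Then some function $f$ on $Y(1)$ has $\Pr_w[a(w)\neq f|_w]=O(\zeta)$.
\end{theorem}

\subsection{Charts and Negligible Errors}
Each proof fixes a parameter $n\geq d$, after passing to a skeleton. A quantity is \emph{negligible} if it is at most $n^a\gamma^b$ for absolute constants $a,b>0$. Only boundedly many pairs $(a,b)$ occur, so for $C$ large every negligible quantity is smaller than any fixed power of $1/n$ that we need. An event holds \emph{almost always} if it fails with negligible probability. We write $Y\approx Y'$ if $\E\|Y-Y'\|$ is negligible. By Markov's inequality, $\|Y-Y'\|$ is then almost always negligible.

\begin{definition}
A \emph{chart system} on level $\ell$ has, for each $B\in X(\ell)$, a distribution over a finite set of labels. A \emph{chart} $x$ is a face $B_x$ together with a label. Some charts are \emph{active}, and an active chart carries a function $\phi_x\colon X_{B_x}(1)\to\Sigma$.
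\end{definition}
Random charts $x,y,z$, faces $W$ and vertices $v$ appearing together are jointly random unless we say otherwise. The labels are drawn independently given the faces.

If two functions are defined on the links of $B$ and $B'$, their distance $\Delta$ is the probability that they differ at a random vertex of the link of $B\cup B'$. Global functions correspond to $B=\emptyset$. We put $\Delta(x,y)=\Delta(\phi_x,\phi_y)$, with $\Delta(x,y)=\infty$ if either chart is inactive, and
\[
M_x(\rho)=\Pr_y[\Delta(x,y)\leq\rho\mid x].
\]
For a second family of functions $\phi'_x$ we write $\Delta'$ and $M'$. Three facts are used repeatedly.
\begin{description}
\item[(P1)] A conditional expectation of a bounded vector valued function changes negligibly if we also condition on charts or faces on which the function does not depend. This is Lemma~\ref{lem:indep}, after averaging over labels.
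\item[(P2)] Almost always, the triangle inequality holds up to a negligible error. Indeed, by (P1) all three distances may be measured in the link of the union of the faces involved.
\item[(P3)] For a set $S$ of active charts put $\nu_W(\sigma)=\Pr_x[x\in S,\ \phi_x|_W=\sigma\mid W]$. By (P1),
\[
\nu_W(\phi_x|_W)\approx\Pr_y[y\in S,\ \phi_y|_W=\phi_x|_W\mid x,W],
\]
and so $\E\|\nu_W\|^2\approx\Pr[x,y\in S,\ \phi_x|_W=\phi_y|_W]$.
\end{description}

\section{Collapsing Nearby Charts}
Both directions of the characterization rest on the following lemma. Its negligible bounds depend only on $n$ and $\gamma$, and not on the chart system.

\begin{lemma}\label{lem:collapse}
Take a chart system on level $\ell$ with $3\ell<d$, and let $\rho,\theta\in[1/n,1]$. Put $H=\{y:M_y(\rho)\geq\theta\}$. There are functions $\phi'_x$ on the active charts such that:
\begin{enumerate}
\item $\Delta(\phi_x,\phi'_x)\leq80\rho/\theta$ for every active $x$.
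\item Almost always, if $y\in H$ and $\Delta(y,z)\leq\rho$, then $\Delta'(y,z)$ is negligible.
\end{enumerate}
\end{lemma}
\begin{proof}
\textbf{Choosing balls.} For a chart $x$, the shells $\{z:R-4\rho<\Delta(x,z)\leq R+4\rho\}$ with $R=8\rho j$ and $1\leq j\leq\lceil2/\theta\rceil$ are disjoint. Choose $R_x\leq24\rho/\theta$ whose shell has probability at most $\theta/2$ given $x$. Say that $x$ \emph{captures} $y$ if $\Delta(x,y)\leq R_x$.

Almost always, $y\in H$ implies $|\Delta(x,y)-R_x|>2\rho$. To see this, condition on $(x,y)$. By (P1), almost always the $\rho$-ball of $y\in H$ has probability at least $0.9\theta$ and the shell of $x$ has probability at most $0.6\theta$. If $|\Delta(x,y)-R_x|\leq2\rho$, then by (P2) all but a negligible part of the ball lies in the shell, which is impossible. Applying (P2) again, we get that almost always
\begin{equation}\label{eq:capture}
y\in H\text{ and }\Delta(y,z)\leq\rho\quad\Longrightarrow\quad x\text{ captures both of }y,z\text{ or neither}.
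\end{equation}

\noindent\textbf{Voting.} Call $(y,z)$ \emph{close} if it satisfies the premise of \eqref{eq:capture}. Define $N(y,v)\in\mathbb R^\Sigma$ by
\[
N_\sigma(y,v)=\Pr_x[x\text{ captures }y,\ \phi_x(v)=\sigma\mid y,v].
\]
Let $m(y,v)$ be the sum of its coordinates and let $m(y)=\Pr_x[x\text{ captures }y\mid y]$. Then $m(y,v)\approx m(y)$ by (P1), and $m(y)\geq\theta$ for $y\in H$. By (P1) we may condition on all of $y,z,v$ in both $N(y,v)$ and $N(z,v)$. So by \eqref{eq:capture}, almost always a close pair has $m(z)\geq\theta/2$, and the probability vectors $N(y,v)/m(y,v)$ and $N(z,v)/m(z,v)$ differ negligibly.

For $\tau\in[1/2,2/3]$ let $\psi_y(v)$ be the symbol $\sigma$ with $N_\sigma(y,v)>\tau m(y,v)$, or a fixed default symbol if there is none. For uniform $\tau$, two probability vectors at distance $\kappa$ give different outcomes with probability at most $12\kappa$, since each has at most one coordinate above $1/2$. Fix $\tau$ so that, almost always, close pairs have $\psi_y(v)=\psi_z(v)$.

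\medskip\noindent\textbf{Bounding the displacement.} Let $y$ be active. If $\psi_y(v)\neq\phi_y(v)$, then at least a third of the mass $m(y,v)$ comes from charts $x$ with $\phi_x(v)\neq\phi_y(v)$. Hence
\[
\E_v\big[m(y,v)1_{\psi_y(v)\neq\phi_y(v)}\mid y\big]\leq3\E_x\big[1_{x\text{ captures }y}\Delta(x,y)\mid y\big]\leq\frac{72\rho}\theta m(y).
\]
As $m(y,v)\approx m(y)$, almost always $m(y)\geq\theta/2$ implies $\Delta(\psi_y,\phi_y)\leq80\rho/\theta$. Put $\phi'_y=\psi_y$ when this last inequality holds, and $\phi'_y=\phi_y$ otherwise. Both items follow.
\end{proof}

\section{Proof of Theorem~\ref{thm:nec}: Weak UG Coboundary is Necessary}
\subsection{From Lists to Charts}
\begin{claim}\label{claim:extend}
Let $\pi$ be $(1-\xi)$-strongly triangle consistent on $G_t[X]$, and let $\gamma\leq\frac1{4t}$. There are functions $\phi_{u,i}\colon X_u(1)\to\{0,1\}$ such that
\[
\Pr_{(u,w)}\big[\phi_{u,i}|_w=L_{\pi(w,u)i}(w)\text{ for all }i\in[m]\big]\geq1-O(\xi).
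\]
\end{claim}
\begin{proof}
Fix $u$ and work in its link, over the alphabet $\{0,1\}^m$. Put $a(w)=(L_{\pi(w,u)i}(w))_i$. For a $2t$-face $T$ of the link, let the $i$th entry of $b(T)$ be the restriction to $T$ of a member of $L'(u\cup T)$ extending $L_i(u)$, if there is one. When \eqref{eq:strong} holds for $(u,T\setminus w,w)$, this member is unique and $b(T)|_w=a(w)$. Apply Theorem~\ref{thm:99} and average over $u$.
\end{proof}

In the setting of Theorem~\ref{thm:nec}, take $d=2k$, $n=k/\alpha$ and $\lambda=\alpha/(Cm)$. Let $\pi$ be $(1-\lambda^3)$-strongly triangle consistent on level $t\leq r$. Our charts are the pairs $(u,i)$, with $i$ uniform in $[m]$ and the functions of Claim~\ref{claim:extend}. All of them are active.

Call $(u,i)$ and $(v,\pi(v,u)i)$ \emph{matched}. For a random triangle $(u,v,w)$, with probability $1-O(\lambda^3)$ all matched pairs over $(u,v)$ agree on $w$. Call an edge \emph{good} if all its matched pairs are at distance at most $4\lambda/t$. By Lemma~\ref{lem:tools}(2), an edge is good whenever these pairs agree on $w$ with conditional probability at least $1-\lambda$. So only an $O(\lambda^2)$ fraction of the edges are bad.

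Call $u$ \emph{typical} if at most a $\lambda$ fraction of its edges are bad and $\Delta(\phi_{u,i},\phi_{u,j})\geq\frac3{4t}$ for all $i\neq j$. The strings in a list are distinct, so by a union bound over $w$ the second condition holds whenever the event in Claim~\ref{claim:extend} has probability at least $3/4$ given $u$. Thus all but an $O(\lambda)$ fraction of the faces are typical. Let $H$ be the set of charts over typical faces. Call two members of $H$ \emph{partners} if they are matched along a good edge.

Apply Lemma~\ref{lem:collapse} with $\rho=4\lambda/t$ and $\theta=\frac1{2m}$. Each function moves by at most $\frac1{8t}$, and the new functions have the following properties.
\begin{enumerate}
\item[(a)] Distinct charts over one typical face are at distance at least $\frac1{2t}$.
\item[(b)] Almost always, partners are at negligible distance.
\item[(c)] By (P1), almost always $x\in H$ implies $\Pr_y[y\text{ is a partner of }x\mid x]\geq\theta'$, where $\theta'=(1-O(\lambda))/m$.
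\end{enumerate}

\subsection{Finding the Global Functions One at a Time}
Call $R\subseteq H$ \emph{closed} if almost always two partners are both in $R$ or both outside it.

\begin{claim}\label{claim:sheets}
There are disjoint closed sets $R_1,\dots,R_m\subseteq H$, each of measure at least $(1-O(\lambda))/m$, and each containing at most one chart over each face.
\end{claim}
\begin{proof}
Let $f\colon X(1)\to\{0,1\}$. By (b) and (P2), almost always the distances of two partners to $f$ differ negligibly. By averaging we can choose $\tau\in[\frac1{10t},\frac1{5t}]$ for which
\[
N(f)=\{x\in H:\Delta(\phi'_x,f)\leq\tau\}
\]
is closed, with an error bound independent of $f$. By (a), $N(f)$ has at most one chart over each face.

Suppose that $f_1,\dots,f_{j-1}$ have been chosen, with $j\leq m$, and let $H'=H\setminus\bigcup_{i<j}N(f_i)$. This set is closed, with at most $m$ times the error above. Its measure $h$ is at least $\Pr[H]/m\geq\frac1{2m}$. We will find $f_j$ such that $R_j=N(f_j)\cap H'$ is large.

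Define $\nu$ as in (P3), from $H'$ and $\phi'$. By (b), (c) and closedness, almost always $x\in H'$ implies that $\nu_W(\phi'_x|_W)$ is at least $\theta'$ minus a negligible term. This holds both for $|W|=s$ and for $|W|=k$.

Choose each $F[A]$ independently, with probability proportional to $\nu_A$. The total mass of $\nu_A$ is $\approx h$, and $\E[\nu_A|_I\mid I]=\nu_I$. So, up to negligible terms, the expected acceptance probability is at least $\E\|\nu_I\|^2/h^2\geq\theta'/h\geq\theta'$. Hence $F$ is accepted with probability at least $(1-\alpha)/m$ for at least an $\frac\alpha{2m}$ fraction of the choices. Also, the expected measure of the faces with $\nu_A(F[A])<\frac1{2m}$ is negligible. Fix a table with acceptance at least $(1-\alpha)/m$ for which this measure is at most $\eta/2$.

The hypothesis of the theorem now gives $f_j$ with
\[
\Pr_{x,A}\Big[x\in H',\ \Delta(\phi'_x|_A,f_j|_A)\leq\frac1{20r}\Big]\geq\frac\eta{4m}.
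\]
By Lemma~\ref{lem:tools}(2) and Chebyshev's inequality, charts with $\Delta(\phi'_x,f_j)>\frac1{10t}$ contribute $O(r/k)\leq\frac\eta{8m}$. So $\Pr[R_j]\geq\frac\eta{8m}$. Since $R_j$ is closed, (c) gives $\Pr[x,y\in R_j]\geq\theta'\Pr[R_j]$ up to a negligible term. The left side is $\approx\Pr[R_j]^2$ by (P1), so $\Pr[R_j]\geq(1-O(\lambda))/m$.
\end{proof}

Each $R_j$ has a chart over a $1-O(\lambda)$ fraction of the faces. So for a $1-O(m\lambda)$ fraction of the faces $u$ there is a permutation $g(u)$ with $(u,g(u)j)\in R_j$ for all $j$. On a good edge between two such faces, $\pi(u,v)g(v)=g(u)$ unless some $R_j$ separates a pair of partners over that edge. This has negligible probability. Hence $g$ has value $1-O(m\lambda)\geq2/3$, which proves Theorem~\ref{thm:nec}.\qed

\section{Proof of Theorem~\ref{thm:inv}: The Inverse Theorem}
By changing $C$, we may assume that $\alpha$ is below a small absolute constant and that $\xi\leq\alpha\delta$. For the same reason it suffices to prove the conclusion with $O(\alpha)$ and $O(\eps)$ in place of $\alpha$ and $\eps$. Take $d=k$ and $n=k/\xi$. From \eqref{eq:params},
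\begin{equation}\label{eq:room}
k/s\geq C/(\alpha\delta)\qquad\text{and}\qquad\eps k\geq C^2/(\alpha^4\delta^2).
\end{equation}
For a face $I$, let $p_I$ be the law of $F[A]|_I$ when $A\sim\mu_k$ is conditioned on containing $I$.

\subsection{From the Test to Charts}
\begin{lemma}\label{lem:charts}
There are $\rho\geq1/k$ and $\theta_0\geq(1-O(\alpha))\delta$ with $\rho/\theta_0\leq\eps$, and a chart system on level $\ell$ in which the label of $x$ includes a string $b_x\sim p_{B_x}$, such that:
\begin{enumerate}
\item $\Pr_x[M_x(\rho)\geq\theta_0]\geq\alpha\theta_0$.
\item Put $\eps'=300\eps$. For any functions $\psi_y\colon X_{B_y}(1)\to\Sigma$,
\[
\Pr_{x,y}\big[x\text{ is active},\ \Delta(\phi_x,\psi_y)\leq\eps',\ \Delta(b_x,\psi_y|_{B_x})>40\eps'\big]\leq\alpha\delta^2 .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
\textbf{Choosing a level.} Let $P(t)=\E_{I\sim\mu_t}\|p_I\|^2$, so that $P(0)=1$ and $P(s)\geq\delta$. Choose $t<s$ with $\frac1{P(t+1)}-\frac1{P(t)}\leq\frac1{\delta s}$, and put $\delta_0=P(t)$. Then $P(t)-P(t+1)\leq\delta_0^2/(\delta s)$.

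For $I'\sim\mu_s$ and $I\subseteq_tI'$, Lemma~\ref{lem:tools}(3) in the link of $I$ gives
\[
P(s)\leq\E\big\|p_{I'}|_I\big\|^2\leq P(t)+O(s/k).
\]
Hence $\delta_0\geq(1-\alpha)\delta$.

For $I\in X(t)$, $a\in\Sigma^I$ and $v\in X_I(1)$, let $h_{I,a}(v)$ be a symbol $\sigma$ maximizing $p_{I\cup v}(a,\sigma)$. Put $p'=p_{I\cup v}|_I$ and $e(a)=p'(a)-\max_\sigma p_{I\cup v}(a,\sigma)$. Then $0\leq e\leq p'$ and $\langle p',e\rangle\leq\|p'\|^2-\|p_{I\cup v}\|^2$. By Lemma~\ref{lem:tools}(3), $\E\|p'\|^2-P(t)=\E\|p'-p_I\|^2=O(1/k)$. Also
\[
\langle p_I,e\rangle\leq\langle p',e\rangle+\tfrac12\|e\|^2+\tfrac12\|p'-p_I\|^2\leq\tfrac32\langle p',e\rangle+\tfrac12\|p'-p_I\|^2 .
\]
Since $1/k\leq\delta/s$, we obtain
\begin{equation}\label{eq:decode}
\E_{I,v}\langle p_I,e\rangle=O\big(\delta_0^2/(\delta s)\big).
\end{equation}

\noindent\textbf{Defining the charts.} Sample $B\sim\mu_\ell$, $b\sim p_B$ and $I\subseteq_tB$. Then $\E[p_I(b|_I)]=\delta_0$. The left side of \eqref{eq:decode} is the expectation of $p_I(b|_I)$ times the fraction of $B\setminus I$ on which $h_{I,b|_I}$ differs from $b$.

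Let $\rho_0=C_1\delta_0/(\alpha\delta s)$ for a large absolute constant $C_1$. For $C$ large, $\frac1{\alpha s}\leq\rho_0\leq\alpha^2\eps$. Call $a\in\Sigma^I$ \emph{popular} if $p_I(a)\geq\alpha\delta_0$. Each $I$ has at most $1/(\alpha\delta_0)$ popular strings. Call $I$ \emph{good} for $(B,b)$ if $b|_I$ is popular and $h_{I,b|_I}$ differs from $b$ on at most $\rho_0\ell$ vertices of $B\setminus I$. Call $(B,b)$ \emph{active} if at least an $\alpha\delta_0$ fraction of its $t$-subsets are good.

Unpopular strings contribute at most $\alpha\delta_0$ to $\E[p_I(b|_I)]$. So do sets $I$ with too many disagreements, by \eqref{eq:decode} and Markov's inequality, and so do good subsets of inactive pairs. Thus
\begin{equation}\label{eq:goodmass}
\E\big[p_I(b|_I)\,1_{(B,b)\text{ active},\ I\text{ good}}\big]\geq(1-3\alpha)\delta_0 .
\end{equation}
The label of a chart $x$ over $B$ consists of $b$ and, if $(B,b)$ is active, a uniformly chosen good set $J$. In that case $x$ is active and $\phi_x$ is the restriction of $h_{J,b|_J}$. The law of $J$ is at most $1/(\alpha\delta_0)$ times uniform. When bounding a probability we may therefore pay this factor and take $J\subseteq_tB$ independently of everything else.

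\medskip\noindent\textbf{Proof of (1).} Let $B^*$ be an $\ell$-face jointly random with $x$, and let $I\subseteq_tB$ be independent of the label. We claim that
\begin{equation}\label{eq:transfer}
\Pr\big[x\text{ active},\ I\text{ good},\ h_{I,b|_I}\text{ and }\phi_x\text{ differ on more than }12\rho_0\ell\text{ vertices of }B^*\big]\leq\alpha\delta_0 .
\end{equation}
Take $J$ uniform, and condition on $I$, $J$ and $U=(B\cup B^*)\setminus(I\cup J)$. Then $B\cap U$ is a uniform subset of $U$ of relative size at least $1/3$. For popular $a\in\Sigma^I$ and $a'\in\Sigma^J$, let $Z\subseteq U$ be the set where $h_{I,a}\neq h_{J,a'}$. The event in \eqref{eq:transfer} implies $|Z|>12\rho_0\ell$ and $|Z\cap B|\leq2\rho_0\ell$ for one such pair. By Chernoff's bound its probability is at most $(\alpha\delta_0)^{-3}e^{-\rho_0\ell/2}$, which is at most $\alpha\delta_0$ by \eqref{eq:room}.

Let $q=\lfloor\alpha/(12\rho_0)\rfloor$, so that $\alpha/(24\rho_0)\leq q\leq s$, and let $Q\subseteq_qB^*$. Define
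\begin{align*}
w_{Q,I}(a)&=\Pr[x\text{ active},\ b|_I=a,\ \phi_x|_Q=h_{I,a}|_Q\mid Q,I],\\
\nu_{Q,I}(\sigma)&=\Pr[x\text{ active},\ \phi_x|_Q=\sigma\mid Q,I].
\end{align*}
The set $Q$ meets a given set of $12\rho_0\ell$ vertices of $B^*$ with probability at most $\alpha$. So \eqref{eq:goodmass} and \eqref{eq:transfer} give $\E\langle w_{Q,I},p_I\rangle\geq(1-5\alpha)\delta_0$. Moreover $\nu_{Q,I}(\sigma)$ is at least the sum of $w_{Q,I}(a)$ over those $a$ with $h_{I,a}|_Q=\sigma$. Therefore
\[
\E\|\nu_{Q,I}\|^2\geq\E\|w_{Q,I}\|^2\geq2\E\langle w_{Q,I},p_I\rangle-\E\|p_I\|^2\geq(1-10\alpha)\delta_0 .
\]
Put $\nu_Q=\E[\nu_{Q,I}\mid Q]$. Lemma~\ref{lem:tools}(3), applied to $I\subseteq_tB$ in the link of $Q$, shows that $\E\|\nu_Q\|^2\geq\E\|\nu_{Q,I}\|^2-O(s/k)$. By (P3) and Lemma~\ref{lem:tools}(2),
\[
\int_0^\infty\Pr[\Delta(x,y)\leq u/q]\,e^{-u}\,du=\E e^{-q\Delta(x,y)}\geq\delta_1:=(1-11\alpha)\delta_0 .
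\]
Hence some $u\geq1$ has $\Pr[\Delta(x,y)\leq u/q]\geq(1-2\alpha+\alpha u)\delta_1$. Otherwise, replacing $u/q$ by $(1+u)/q$ would bound the integral strictly below $\delta_1$.

Put $\rho=u/q$ and $\theta_0=(1-\alpha)\Pr[\Delta(x,y)\leq\rho]$. Item (1) follows by averaging. We have $\theta_0\geq(1-O(\alpha))\delta$, and
\[
\frac\rho{\theta_0}\leq\frac2{\alpha q\delta_0}\leq\frac{48C_1}{\alpha^3\delta s}\leq\eps .
\]

\noindent\textbf{Proof of (2).} Let $B^*$ be jointly random with $x$ and $y$. The event in (2) implies one of the following three events, for an active $x$.
\begin{itemize}
\item $\Delta(\phi_x,\psi_y)\leq\eps'$, but the two functions differ on more than $2\eps'\ell$ vertices of $B^*$. This has probability $O(1/(\eps\ell))$ by Lemma~\ref{lem:tools}(2).
\item $h_{J,b|_J}$ and $\psi_y$ differ on at most $2\eps'\ell$ vertices of $B^*$, but on more than $8\eps'\ell$ vertices of $B\setminus J$. Take $J$ uniform, condition on $y$, $J$ and $(B\cup B^*)\setminus J$, and sum over the popular strings. The probability is at most $(\alpha\delta_0)^{-2}e^{-\eps'\ell/2}$.
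\item $b$ and $\psi_y$ differ on at most $9\eps'\ell$ vertices of $B\setminus J$, but on more than $40\eps'\ell$ vertices of $B$. Take $J$ uniform and condition on $B,b,y$. The probability is at most $(\alpha\delta_0)^{-1}e^{-\eps'\ell}$.
\end{itemize}
These cases are exhaustive because $J$ is good and $\rho_0\leq\eps'$. By \eqref{eq:room} the three bounds sum to at most $\alpha\delta^2$.
\end{proof}

\subsection{Generating a Gap}
Put $\zeta=(\alpha\delta\xi)^2/C_2$ for a large absolute constant $C_2$, and put $\omega=\zeta^2$ and $\rho_*=\eps\theta_0$. Then $\omega\geq n^{-O(1)}$, so negligible quantities are smaller than $\omega$. The lower bound on $r$ gives $e^{-\rho_*r/2}\leq\omega$.

\begin{lemma}\label{lem:gap}
There are functions $\phi'_x$ with $\Delta(\phi_x,\phi'_x)\leq240\eps$, a number $\theta\geq\theta_0$, sets $H,S$ of active charts and a negligible $\kappa$ with the following properties. Call $x,y$ \emph{twins} if both lie in $S$ and $\Delta'(x,y)\leq\kappa$, and put $c(x)=\Pr_y[x,y\text{ are twins}\mid x]$.
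\begin{enumerate}
\item $\Pr[H]\geq\omega$, and almost always $x\in H$ implies $c(x)\geq\theta-\kappa$.
\item $\Pr[x,y\in S,\ \kappa<\Delta'(x,y)\leq\rho_*/2]\leq2\omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:collapse} with $(\rho,\theta_0)$. Then, for $j=1,2,\dots$, put $\theta_j=(3/2)^j\theta_0$. If the current functions satisfy $\Pr[M_x(\rho_*)\geq\theta_j]\geq\omega$, apply the lemma to them with $(\rho_*,\theta_j)$, and otherwise stop. The process stops once $\theta_j>1$, if not earlier. The total displacement is at most $80(\eps+\sum_{j\geq1}\rho_*/\theta_j)=240\eps$.

Let $\theta$, $H$ and $\phi'$ belong to the last application. Then $\Pr[H]\geq\omega$ and
\begin{equation}\label{eq:stop}
\Pr[M'_x(\rho_*)\geq3\theta/2]<\omega .
\end{equation}
We use item (2) of Lemma~\ref{lem:collapse} only for this last application. It gives a negligible $\kappa_1$ such that almost always $x\in H$ implies $M'_x(\kappa_1)\geq\theta-\kappa_1$. By (P1) and (P2) there is a negligible $\kappa_2\geq\kappa_1$ such that almost always, $x\in H$ and $\Delta'(x,y)\leq\kappa_1$ imply $M'_y(\kappa_2)\geq\theta-\kappa_2$. Let
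\[
S=\{y:M'_y(\kappa_2)\geq\theta-\kappa_2\}.
\]
Item (1) then holds for a suitable negligible $\kappa$.

For (2), suppose that $x,y\in S$, $\Delta'(x,y)\leq\rho_*/2$ and $M'_x(\rho_*)<3\theta/2$, and condition on $(x,y)$. By (P1) and (P2), the following hold almost always and up to negligible errors. The $\kappa_2$-balls of $x$ and $y$ each have probability at least $\theta$. Both lie in the $\rho_*$-ball of $x$, which has probability at most $3\theta/2$. So they intersect in a set of probability at least $\theta/3$, and (P2) shows that $\Delta'(x,y)$ is negligible. Enlarging $\kappa$ and using \eqref{eq:stop} proves (2).
\end{proof}

\subsection{Constructing the Lists}
Let $W$ be a random face of any size between $r$ and $\ell$. Almost always, twins agree on $W$. By Lemma~\ref{lem:gap}(2) and Lemma~\ref{lem:tools}(2),
\begin{equation}\label{eq:twins}
\Pr[x,y\in S\text{ agree on }W\text{ but are not twins}]\leq4\omega .
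\end{equation}
Define $\nu_W$ as in (P3), from $S$ and $\phi'$. Then (P1), (P3) and \eqref{eq:twins} give
\[
\E\big[1_{x\in S}\,|\nu_W(\phi'_x|_W)-c(x)|\big]\leq5\omega .
\]
By averaging, fix $\tau\in[(1-2\alpha)\theta,(1-\alpha)\theta]$ with $\Pr[|c(x)-\tau|\leq\zeta]\leq2\zeta/(\alpha\theta)$. Define
\[
L(W)=\{\sigma:\nu_W(\sigma)\geq\tau\},\qquad S^*=\{x:c(x)\geq\tau\}\subseteq S.
\]
Say that $x$ is \emph{listed on $W$} if $x\in S$ and $\phi'_x|_W\in L(W)$. By Markov's inequality,
\begin{equation}\label{eq:listed}
\Pr[\text{exactly one of ``$x\in S^*$'' and ``$x$ is listed on $W$'' holds}]\leq\eta:=\frac{2\zeta}{\alpha\theta}+5\zeta .
\end{equation}
Note that $\eta/\tau+\omega/\tau^2=O(\alpha\xi^2/C_2)$.

\paragraph{The lists are non-empty.}
By Lemma~\ref{lem:gap}(1) and (P3), almost always $x\in H$ implies $\nu_W(\phi'_x|_W)\geq\tau$. So $\Pr[x\in H,\ L(W)=\emptyset]$ is negligible. By (P1) and $\Pr[H]\geq\omega$, so is $\Pr[L(W)=\emptyset]$.

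\paragraph{The lists are consistent.}
Let $B\sim\mu_\ell$ and $W\subseteq_jB$. By (P1), $\nu_B|_W\approx\nu_W$. By \eqref{eq:listed}, a chart is listed on exactly one of $B,W$ with probability at most $2\eta$. Restriction can fail to be a bijection in three ways.
\begin{itemize}
\item Some $\sigma\in L(B)$ has $\sigma|_W\notin L(W)$. Then charts of conditional measure at least $\tau$ are listed on $B$ and not on $W$. This has probability at most $2\eta/\tau$.
\item Some $\sigma\in L(W)$ has no extension in $L(B)$. Almost always $\nu_B|_W(\sigma)\geq\tau/2$, and the charts counted there are listed on $W$ and not on $B$. This has probability $O(\eta/\tau)$.
\item Two members of $L(B)$ agree on $W$. Then the non-negative quantity $\|\nu_B|_W\|^2-\|\nu_B\|^2$ is at least $2\tau^2$. Its expectation is $\approx\Pr[x,y\in S\text{ agree on }W\text{ but not on }B]\leq5\omega$. So this has probability $O(\omega/\tau^2)$.
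\end{itemize}
In particular, two disjoint $r$-subsets of $B$ have lists of the same size except with probability $O(\alpha\xi^2/C_2)$. By Lemma~\ref{lem:tools}(1), one size $m$ occurs except with probability of the same order, and $m\geq1$. So $L$ is an $m$-valued function with error $\xi$.

\paragraph{The lists explain the table.}
By \eqref{eq:listed}, $\Pr[S^*]\geq(1-\xi)m\tau-\eta$. Take $x$, $y$ and an $r$-face $W$ jointly random. Outside an event of probability $O(\eta)+\alpha\delta^2$, the following reasoning is valid.

Suppose that $x\in S^*$ and $y$ is a twin of $x$. Then $x$ is listed on $W$, and $y$ agrees with $x$ there, so $y$ is listed on $W$. Hence $y\in S^*$, and so $y$ is listed on $B_x$. Also $\Delta(\phi_x,\phi'_y)\leq300\eps$ by (P2). By Lemma~\ref{lem:charts}(2), $b_x$ is within $40\eps'$ of $\phi'_y|_{B_x}\in L(B_x)$.

Every $x\in S^*$ has twins of conditional measure at least $\tau$. Therefore $b_x$ is within $40\eps'$ of a member of $L(B_x)$ with probability at least
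\[
\Pr[S^*]-\frac{O(\eta)+\alpha\delta^2}\tau\geq(1-O(\alpha))m\delta .
\]
The pair $(B_x,b_x)$ is distributed as $(B,F[A]|_B)$, so Theorem~\ref{thm:inv} follows.\qed

\section{Proof of Theorem~\ref{thm:suf}: Weak UG Coboundary is Sufficient}
\subsection{Correcting an Assignment}
\begin{lemma}\label{lem:correct}
If a $(1-\xi)$-triangle consistent instance on $G_t[X]$ has an assignment of value at least $2/3$, then it has one of value $1-O(\xi+t^2\gamma)$.
\end{lemma}
\begin{proof}
We may assume that $\xi+t^2\gamma$ is small. Replacing $\pi(u,v)$ by $g(u)^{-1}\pi(u,v)g(v)$, we may also assume $\Pr[\pi(v,w)=\mathrm{id}]\geq2/3$. By Lemma~\ref{lem:indep} and triangle consistency, all but an $O(\xi+t^2\gamma)$ fraction of the faces $u$ have $\Pr[\pi(u,v)=\pi(u,w)\mid u]\geq0.65$. For these $u$, Lemma~\ref{lem:tools}(1) gives a value $g'(u)$ that $\pi(u,w)$ takes with probability at least $0.6$.

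Apply Lemma~\ref{lem:indep} again. For all but an $O(\xi+t^2\gamma)$ fraction of the edges $(u,v)$, each of the events $\pi(u,w)=g'(u)$ and $\pi(v,w)=g'(v)$ has conditional probability at least $0.55$, and the triangle is inconsistent with conditional probability below $0.1$. Some $w$ then shows that $\pi(u,v)=g'(u)g'(v)^{-1}$.
\end{proof}

\subsection{Splitting the Multi-Valued Function}
Apply Theorem~\ref{thm:inv} with $\alpha/2$, $\eps/4$, lowest level $\lceil r/4\rceil$ and error $\xi'=\alpha\delta^3\xi/C_3$, where $C_3$ is a large absolute constant. This is allowed after increasing $C$. We get an $m$-valued function $L$ with $m\leq\frac1{(1-\alpha)\delta}\leq2/\delta$.

\paragraph{Designing the instance.}
Order each list on level $r$. If $L(u\cup v)$ has size $m$ and restricts bijectively to both $L(u)$ and $L(v)$, let $\pi(u,v)$ be the induced matching. Otherwise let it be the identity. With $L'=L$ on level $3r$, equation \eqref{eq:strong} holds over the alphabet $\Sigma$ with probability $1-O(\xi')$.

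To make the lists Boolean, apply an independent random map $\Sigma\to\{0,1\}$ at each vertex. Two strings on $u$ that differ in $j$ places become equal with probability $2^{-j}$. This is also the probability that they agree on a uniformly random subset of $u$. Such a subset has size at least $r/4$ except with probability $e^{-r/16}\leq\xi'$. So the expected fraction of faces $u$ whose list acquires a repetition is $O(m^2\xi')$. Fix maps achieving this bound, and replace defective lists by arbitrary lists of $m$ distinct strings. Since $O(m^2\xi')\leq\xi$, the instance $\pi$ is $(1-\xi)$-strongly triangle consistent.

\paragraph{Applying weak UG coboundary expansion.}
The hypothesis and Lemma~\ref{lem:correct} give $g$ of value $1-O(\xi')$. Return to the lists over $\Sigma$ and put $a(w)=(L_{g(w)i}(w))_{i\in[m]}$, a table over $\Sigma^m$.

Let $T\in X(2r)$ and $u\in X(r)$ be jointly random. Extend each entry of $a(u)$ to a member of $L(u\cup T)$ and restrict it to $T$. With probability $1-O(\xi')$ this is well defined and agrees with $a(w)$ on $w\subseteq_rT$. Choosing the best $u$ for each $T$ gives a table $b$ as in Theorem~\ref{thm:99}. That theorem gives $f_1,\dots,f_m\colon X(1)\to\Sigma$ with $L(w)=\{f_1|_w,\dots,f_m|_w\}$ for a $1-O(\xi')$ fraction of the $r$-faces.

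\paragraph{Concluding the global structure.}
For a $1-O(\xi')$ fraction of the $\ell$-faces $B$, every $\sigma\in L(B)$ satisfies $\sigma|_w\in\{f_1|_w,\dots,f_m|_w\}$ for at least half of the $r$-subsets $w$ of $B$. A string that is $\eps/4$-far from every $f_i|_B$ does so for a fraction at most $me^{-\eps r/4}<1/2$. Hence $F[A]|_B$ is within $\eps/2$ of some $f_i|_B$ with probability at least $(1-\alpha/2)m\delta-O(\xi')$. For one fixed $i$ this probability is at least $(1-3\alpha/4)\delta$.

Finally, if $\Delta(F[A],f_i|_A)>\eps$, the distance on $B\subseteq_\ell A$ is at most $\eps/2$ with probability at most $e^{-\eps\ell/8}\leq\alpha\delta/4$. This proves Theorem~\ref{thm:suf}.\qed

\subsection{Deriving Theorem~\ref{thm:threshold}}
For fixed $k$, the $2k$-skeleta of the $X_i$ are $o(1)$ two-sided expanders. The implications (2)$\Rightarrow$(1) and (3)$\Rightarrow$(4) are immediate.

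For (1)$\Rightarrow$(3), choose $\alpha\leq1/2$ such that $(1-\alpha)/m$ is sound. Given $r$, use soundness with $\eps=\frac1{20r}$ and $k$ large. Theorem~\ref{thm:nec} applies to each $m'\leq m$ and gives (3) with $\xi=(\frac\alpha{Cm})^3$.

For (4)$\Rightarrow$(2), let $\delta>1/(m+1)$ and $\eps>0$. Choose $\alpha$ with $(1-\alpha)\delta>1/(m+1)$, and put $\lambda=\eps\delta/(2C)$. Take $r$ large as in (4) and put $\xi=e^{-\lambda r}$. Then \eqref{eq:params} holds for all large $k$ and $i$, and Theorem~\ref{thm:suf} shows that $\delta$ is sound.

Suppose finally that $\delta^*=0$. Then the proof of (1)$\Rightarrow$(3) works with $\alpha=1/2$ for every $m$. So for large $k$ and $i$, $X_i$ is a weak $(m,\lfloor k/20\rfloor,k^{-2})$ UG coboundary expander for all $m\leq\sqrt k$. Theorem~\ref{thm:suf} with $\alpha=1/2$ gives the last assertion.\qed

\section{Proof of Theorem~\ref{thm:examples}: UG Coboundary Expansion for Quotient Complexes}
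\subsection{The Construction}
Fix $d$ and a finite group $\Gamma$ acting on finite sets $\mathcal C_1$ and $\mathcal C_2$. A \emph{shape} is a simplicial complex with at most $2d$ vertices and faces of size at most $d$. A \emph{coloring} of a shape gives its vertices colors in $\mathcal C_1$ and its edges colors in $\mathcal C_2$. The group $\Gamma$ acts on colorings.

For each non-empty $S\subseteq[N]$ of size at most $d$, independently choose a uniformly random orbit $O(S)$ of colorings of the simplex on $S$. A \emph{copy} of a shape $K$ is an injection of its vertices into $[N]$ together with a coloring, such that the coloring of each face lies in the orbit chosen for its image.

Fix a coloring of $K$, a vertex $v$ and an injection of the other vertices. Each unused point of $[N]$, as an image of $v$, satisfies the constraints on the faces through $v$ independently, with a positive probability depending only on $K$ and $v$. By Chernoff's bound and a union bound, we may fix the orbits so that the number of such points is always $1\pm o(1)$ times its expectation, as $N\to\infty$. Adding vertices one at a time gives the following, up to $o(1)$ in total variation.
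\begin{itemize}
\item A uniform copy of $K$ has a uniform coloring, and restricts to a uniform copy of each induced subshape. The second statement also holds given the copy of a smaller induced subshape.
\item If $K$ is the union of two induced subshapes, their copies are independent given the common part.
\end{itemize}

To obtain bounded degree we use a second complex. By the main theorem of~\cite{DOV}, after passing to a skeleton, for all $d$ and $\gamma_Z>0$ there is an infinite bounded degree family of $d$-dimensional $\gamma_Z$ two-sided local spectral expanders $Z$ with the following property. For $t\leq d/6$ and $m\leq d$, every $(1-\xi)$-triangle consistent instance over $S_m$ on $G_t[Z]$ has an assignment of value $1-O(t^{a}\xi)$, where $a$ is absolute.\footnote{Level $1$ follows from level $2$. Pick a vertex $v_e$ of each edge $e$, and let $\hat g$ solve the instance $\pi(v_e,v_{e'})$. By Lemma~\ref{lem:tools}(1), $\pi(v,v_e)\hat g(e)$ is essentially a function of $v$, and this function solves $\pi$. The additional error $O(\gamma_Z)$ is harmless below.}

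Define $X$ on $[N]\times Z(1)$ as follows. Take a uniform copy of the simplex on $d$ vertices, with images $x_1,\dots,x_d$, and independently an ordered face $(z_1,\dots,z_d)$ of $Z$. Output the face $\{(x_j,z_j)\}_j$. If we also keep the coloring we speak of a \emph{colored} face, written $\tilde u$ above a face $u$. The colored faces above $u$ form one $\Gamma$-orbit and are equally likely. The degree of $X$ is bounded independently of the size of $Z$.

From now on $o(1)$ refers to $N\to\infty$ and $\gamma_Z\to0$ with $d$ fixed. We obtain HDX sequences by letting $d\to\infty$ slowly enough.

\begin{claim}\label{claim:spectral}
$X$ is an $o(1)$ two-sided local spectral expander. Lemmas~\ref{lem:indep} and~\ref{lem:tools} also hold for colored faces, with $\gamma=o(1)$.
\end{claim}
\begin{proof}
Fix a copy of a simplex $S$ with at most $d-2$ vertices. Consider the graph on its one-vertex extensions whose edges are its two-vertex extensions. Two steps of the random walk give a nearly uniform copy of the shape with facets $S\cup\{i,j\}$ and $S\cup\{j,l\}$. Deleting $j$ leaves the union of $S\cup\{i\}$ and $S\cup\{l\}$, so the endpoint is nearly uniform from every start. Thus the second singular value is $o(1)$.

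The link of a colored face is the tensor product of this graph with a link of $Z$. Such a bound on links is all that the two lemmas use. The link of an uncolored face is obtained by fixing any of its colorings and forgetting colors, which cannot increase the second singular value.
\end{proof}

\subsection{Instances Give Homomorphisms}
Let $t\leq d/6$ and $m\leq d$. Let $\pi$ be a $(1-\xi)$-triangle consistent instance over $S_m$ on $G_t[X]$, and put $\xi'=t^a\xi+o(1)$. Assume that $t|\Gamma|\xi'$ is below a small absolute constant.

\begin{claim}\label{claim:cone}
There is a map $g$ from colored $t$-faces to $S_m$ such that $\pi(u,v)=g(\tilde u)g(\tilde v)^{-1}$ on a $1-O(\xi')$ fraction of the colored edges.
\end{claim}
\begin{proof}
We use the cones method~\cite{Gro,DDb}. Fix an order on $Z(1)$. A colored $t$-face is then a pair $(w,z)$, where $w$ is a copy of the ordered simplex on $t$ vertices and $z\in Z(t)$. We describe a shape by its facets, written as unions of blocks of $t$ vertices. In this proof ``usually'' means with probability $1-O(\xi)-o(1)$.

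Given $w,w_0,z$, choose $u$ by extending to the shape with facets $wu,\,uw_0$, and choose a neighbor $z'$ of $z$. Let $P_z(w,w_0)$ be the most likely value of
\[
\pi\big((w,z),(u,z')\big)\,\pi\big((u,z'),(w_0,z)\big).
\]
We claim that the product usually takes this value. Compare two independent samples $(u,z')$ and $(u',z'')$. By Lemma~\ref{lem:indep} we may take $z,z',z''$ jointly random in $Z$, together with a fourth face $z'''$. Add a block $u''$ using the shape with facets $u''wu,\ u''uw_0,\ u''w_0u',\ u''u'w$. The two paths form a $4$-cycle, which is filled by four triangles through $(u'',z''')$. Each is within $o(1)$ of a random triangle, so the two products usually agree. This proves the claim about $P_z$.

Now put
\[
\pi'\big((w_1,z_1),(w_2,z_2)\big)=P_{z_1}(w_1,w_0)^{-1}\,\pi\big((w_1,z_1),(w_2,z_2)\big)\,P_{z_2}(w_2,w_0).
\]
Use the shape with facets $uw_0,\ uw_1w_2,\ uw_1'w_2'$, and take $z_1,z_2,z'$ jointly random. Computing both factors $P$ through $(u,z')$ shows that $\pi'$ usually equals
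\[
\pi\big((w_0,z_1),(u,z')\big)\,\pi\big((u,z'),(w_0,z_2)\big).
\]
The same holds with $w_1'w_2'$ in place of $w_1w_2$, and $w_0$, $w_1w_2$, $w_1'w_2'$ are nearly independent. So for a suitable fixed $w_0$, the instance $\pi'$ usually equals its majority value $\pi_Z(z_1,z_2)$ given $z_1,z_2$. We take $\pi_Z$ to be the identity when there is no majority.

Thus $\pi_Z$ is an instance on $G_t[Z]$ that is usually triangle consistent. It has an assignment $g_Z$ of value $1-O(\xi')$. Put $g(w,z)=P_z(w,w_0)g_Z(z)$.
\end{proof}

Let $h\in\Gamma$. Since $\pi$ ignores colors, $g(h\tilde u)^{-1}g(\tilde u)$ is the same at the two ends of a $1-O(\xi')$ fraction of the colored edges. By Lemma~\ref{lem:tools}(1) there is $\chi(h)\in S_m$ with
\begin{equation}\label{eq:mono}
\Pr\big[g(h\tilde u)=g(\tilde u)\chi(h)^{-1}\big]\geq1-O(\xi').
\end{equation}
Applying this to $h$, $h'$ and $hh'$ shows that $\chi\colon\Gamma\to S_m$ is a homomorphism. If $\chi$ is trivial, then $g$ is constant above all but an $O(|\Gamma|\xi')$ fraction of the faces. In that case $\pi$ has an assignment of value at least $2/3$.

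\begin{claim}\label{claim:trivial}
Suppose that every subgroup of $\Gamma$ of index at most $m$ has the same orbits on $\mathcal C_1$ as $\Gamma$. If $\pi$ is also $(1-\xi)$-strongly triangle consistent, then $\chi$ is trivial.
\end{claim}
\begin{proof}
Put $a_i(\tilde w)=L_{g(\tilde w)i}(w)$. By Claims~\ref{claim:extend} and~\ref{claim:cone}, with probability $1-O(\xi')$ we have $a_i(\tilde w)=\phi_{u,g(\tilde u)i}|_w$ for all $i$. Evaluate both sides at a random colored vertex $\tilde v$ of $\tilde w$. The right side does not depend on the rest of $\tilde w$. Lemma~\ref{lem:tools}(1) therefore gives functions $f_i$ on colored vertices with $a_i(\tilde w)(v)=f_i(\tilde v)$ for all $i$, with probability $1-O(\xi')$.

By \eqref{eq:mono}, a $1-O(|\Gamma|\xi')$ fraction of the colored vertices satisfy $f_i(h\tilde v)=f_{\chi(h)^{-1}i}(\tilde v)$ for all $i$ and $h$. Take such a vertex, and any $i$ and $h$. The stabilizer of $i$ has index at most $m$, so it contains some $h'$ with $h'\tilde v=h\tilde v$. Hence $f_{\chi(h)^{-1}i}(\tilde v)=f_i(h'\tilde v)=f_i(\tilde v)$.

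By a union bound over $t$ vertices, some $\tilde w$ has $a_{\chi(h)^{-1}i}(\tilde w)=a_i(\tilde w)$ for all $i$ and $h$. The strings in a list are distinct, so $\chi$ is trivial.
\end{proof}

Under the hypothesis on $\Gamma$ in Claim~\ref{claim:trivial}, $X$ is therefore a weak $(m,r,\xi)$ UG coboundary expander with $\xi=\Omega(r^{-a-1}/|\Gamma|)$. So the resulting sequence satisfies condition (4) of Theorem~\ref{thm:threshold}.

\subsection{Choosing the Group}
\paragraph{Proof of (1).}
Let $\Gamma=\mathbb Z_2$ act on $\mathcal C_2=\mathbb Z_2$ by translation, and let $\mathcal C_1$ be a point. Claim~\ref{claim:trivial} applies for all $m$, so the threshold is $0$.

For $t\geq2$, pick an edge $e_u$ inside each $t$-face $u$. Put $\pi(u,v)=c(e_u)+c(e_v)\in\mathbb Z_2$, where $c$ is either of the two colorings of $u\cup v$. Every triangle is consistent. For any $g\colon X(t)\to\mathbb Z_2$, the sign $(-1)^{c(e_u)+g(u)}$ has mean zero on colored faces. By Claim~\ref{claim:spectral} it is equal at the two ends of an edge with probability $1/2+o(1)$, and this probability is the value of $g$.

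One may also take $Z$ to be a large complete complex, by \cite[Lemma 6.3]{BM}. This example then has uniform $\mu_d$, as in the convention of that paper.

\paragraph{Proof of (2).}
Let $\Gamma=S_m$ act on $\mathcal C_1=[m]$, and let $\mathcal C_2$ be a point. An intransitive subgroup lies in some $S_j\times S_{m-j}$ with $0<j<m$, so it has index at least $m$. Hence Claim~\ref{claim:trivial} applies to list sizes below $m$, and the threshold is at most $1/m$.

Choose a random coloring of each $k$-face $A$, and let $F[A]$ be the indicator of color $1$. Given $I$, the string $F[A]|_I$ takes at most $m$ values, so $F$ passes with probability at least $1/m$. Any $f\colon X(1)\to\{0,1\}$ differs from this indicator on at least a $1/m$ fraction of the colored vertices. By Lemma~\ref{lem:tools}(2) for colored faces,
\[
\Pr_A\Big[\Delta(F[A],f|_A)\leq\frac1{2m}\Big]\leq|\Gamma|\cdot O(m/k)+o(1).
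\]
So $1/m$ is not sound, and the threshold equals $1/m$.

\paragraph{Proof of (3).}
Take the previous example with $\Gamma=S_3$. Consider any $(1-4^{-r}/C)$-triangle consistent instance on level $t\leq r$, over any symmetric group. A transposition $h$ fixes a random colored $t$-face with probability $3^{-t}-o(1)$. For large $C$ this exceeds the error in \eqref{eq:mono}, so $\chi(h)=\mathrm{id}$. Transpositions generate $S_3$, so $\chi$ is trivial and the instance has an assignment of value at least $2/3$.\qed

\subsection{The Range of $\delta$ is Optimal}\label{sec:opt}
The term $s/k$ in \eqref{eq:params} is needed already on the complete complex, by an example of Dinur and Goldenberg~\cite{DG}. Take an independent random function $f_v$ for each vertex $v$, and put $F[A]=f_{\min A}|_A$. The test passes with probability $\Omega(s/k)$, but no function has agreement of that order when $k$ is large and $\eps\leq1/4$ is fixed.

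For the term $1/(\eps s)$, let $\eps=\frac1{8J}$ for an integer $J$, assume $\eps s\geq1$, and put $\delta=\frac1{25\eps s}$. Take a prime $p\in(2/\delta,4/\delta]$. Let $\Gamma=\mathbb Z_p$ act on a set $\mathcal C_1$ consisting of $\mathbb Z_p$ and $(J-1)p$ fixed points, and let $\mathcal C_2$ be a point. Claim~\ref{claim:trivial} applies to all $m\leq2/\delta$. So for $k$ large, every hypothesis of Theorem~\ref{thm:suf} on $X$ and the parameters holds, except for the lower bound $\delta\geq C/(\alpha^3\eps s)$.

Choose a coloring of each $A$, and let $F[A]$ indicate the colors $1,\dots,\frac{p-1}2\in\mathbb Z_p$. If $j$ vertices of $I$ are colored in $\mathbb Z_p$, then $F[A]|_I$ takes at most $2j+1$ values. Since $\E j=s/J+o(1)$, convexity shows that the test passes with probability at least $1/(1+24\eps s)\geq\delta$. On the other hand, every $f$ errs on at least a $2\eps$ fraction of the colored vertices. As before,
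\[
\Pr_A[\Delta(F[A],f|_A)\leq\eps]\leq p\cdot O\big(1/(\eps k)\big)+o(1)=O(s/k)+o(1),
\]
so the conclusion of Theorem~\ref{thm:suf} fails.

\end{document}
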